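# ℤ/2 harmonic 1-forms that exist for every metric

Claude

*Autonomous unpublished manuscript*

ℤ/2 harmonic 1-forms obstruct the extension of Uhlenbeck's compactness theorem to PSL(2;ℂ). This article proves that a closed manifold of dimension at least five has such a form for every metric if and only if its fundamental group acts on an ℝ-tree without a fixed point. The same holds in dimension four after connected sum with copies of $S^2\times S^2$. In dimension three, metrics with no such form are constructed on infinitely many closed hyperbolic manifolds.

---

Taubes [T1] proved that a sequence of PSL(2;ℂ) connections on a closed 3-manifold with an $L^2$ curvature bound has a subsequence that either converges as in Uhlenbeck's theorem or, after renormalization, yields a ℤ/2 harmonic 1-form. Section 1c of [T1] raises the question of what these forms mean topologically.

For ordinary harmonic 1-forms, Hodge theory gives the answer: they exist exactly when the fundamental group acts nontrivially on the line by translations. For the ℤ/2 version, existence depends on the metric. The round 3-sphere has none, yet Chen and He [CH] found a metric with one on every closed oriented 3-manifold. The question is therefore which manifolds have them for *every* metric. Theorem 1.1a answers it in dimensions five and higher, and Theorem 1.1b answers it stably in dimension four. The three-dimensional version is a conjecture of W. Sun [Su], and Theorem 1.2 proves it for infinitely many hyperbolic manifolds.

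## 1. The Hodge theorem for ℤ/2 harmonic 1-forms

### a) Theorems 1.1a and 1.1b

The statements need two sets of definitions.

*Part 1*: Let $M$ be a connected Riemannian manifold of dimension $n\ge3$. A *two-valued 1-form* $\nu$ is a section of $T^*M/\{\pm1\}$. Its zero set is denoted by $Z$. Call $\nu$ *harmonic* when the following hold:

- $\nu$ is continuous.
- Near each point of $M-Z$, it is $\pm$ a smooth, closed and coclosed 1-form.
- The function $|\nabla\nu|$, taken to be zero on $Z$, is locally square integrable.

A *ℤ/2 harmonic 1-form* is a harmonic two-valued 1-form that is not identically zero. These are the objects described in [T1, (1.2)]; the growth condition imposed there follows from Lemma 2.1 below. Nothing is assumed about the regularity of $Z$.

A metric on a closed manifold is *form-free* if it has no ℤ/2 harmonic 1-form. By Lemma 2.2, this is an open condition in the $C^1$ topology.

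*Part 2*: A group has *property* Fℝ if each of its isometric actions on a complete ℝ-tree has a fixed point. Finite groups and SL(3;ℤ) are examples.

**Theorem 1.1a**: *Let $M$ be a closed manifold of dimension $n\ge5$. Every metric on $M$ has a ℤ/2 harmonic 1-form if and only if $\pi_1(M)$ does not have property* Fℝ.

**Theorem 1.1b**: *Let $M$ be a closed manifold of dimension $n\ge4$, and let $M_k$ be its connected sum with $k$ copies of $S^2\times S^{n-2}$.*

- *If $\pi_1(M)$ has property* Fℝ*, then $M_k$ has a form-free metric for all large $k$.*
- *Otherwise no $M_k$ has a form-free metric.*

### b) The case of dimension 3

The fundamental group of a closed oriented 3-manifold fails to have property Fℝ exactly when the manifold is reducible or Haken [MS]. He, Wentworth and Zhang [HWZ] proved that these manifolds have no form-free metric. Sun [Su] found form-free metrics on the irreducible non-Haken Seifert manifolds, and conjectured that they exist on the remaining manifolds, the non-Haken hyperbolic ones. No hyperbolic example seems to have been known.

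**Theorem 1.2**: *Let $M_0$ be a bundle over the circle whose fiber is a torus minus a disk, with monodromy $A\in \mathrm{SL}(2;\mathbb Z)$ such that $|\mathrm{tr}A|>2$. Let $\lambda,\mu$ be a basis of $H_1(\partial M_0)$ with $\lambda$ the boundary of the fiber. There exists $\varepsilon>0$ such that if $a,b$ are coprime and $0<|b|<\varepsilon|a|$, then the Dehn filling of $M_0$ along $a\lambda+b\mu$ has a form-free metric.*

All but finitely many of these fillings are hyperbolic [Th]. They include the homology spheres obtained by $1/a$ surgery on the figure eight knot with $|a|$ large.

### c) PSL(2;ℂ) connections

As in [T1], let $A$ be a connection on a principal SO(3) bundle, let $\mathfrak a$ be a 1-form with values in the adjoint bundle, and set

$$\mathfrak F(A+i\mathfrak a)=\int_M |F_A-\mathfrak a\wedge\mathfrak a|^2+|d_A\mathfrak a|^2+|d_A^*\mathfrak a|^2 .$$

**Theorem 1.3**: *Given a form-free metric on a closed manifold, there exists $\kappa$ such that every pair $(A,\mathfrak a)$ obeys*

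$$\int_M |F_A|^2+|\nabla_A\mathfrak a|^2+|\mathfrak a|^2\le\kappa\,(1+\mathfrak F(A+i\mathfrak a)).$$

Thus, for the metrics of Theorem 1.2, the divergent alternative in [T1, Theorem 1.1a] never occurs. In dimension four, the value of $\mathfrak F$ on a solution of the complex self-duality equations [T1, (1.4)] is determined by the bundle. The metrics of Theorem 1.1b therefore give a priori $L^2$ bounds for the curvatures of these solutions.

### d) Earlier work, and what is left open

The existence half of Theorems 1.1a,b is not new in substance. It is the argument of [HWZ], based on the theory of harmonic maps to trees [GS], [KS], [XS]. The new content is the construction of form-free metrics.

Several tools are borrowed. Lemma 2.1 applies Almgren's theory of multivalued functions [DS], whose relevance here goes back to [T1] and [Zh]. The tensor behind Lemma 2.3 appears in [T1, Lemma 7.3]. Proposition 3.2 is in the spirit of the theorems of Haefliger and Novikov on foliations. The tree in its proof was constructed for $n=3$ in [HWZ], and the use of Stokes' theorem there follows Wenger [We]. The weights are Witten's [Wi]. Surgery has been used to remove harmonic spinors [ADH], and an adiabatic limit is also the method of [Su]. Theorem 1.3 uses a weak form of the limiting argument of [T1].

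Two cases are not settled here: Sun's conjecture in general, and dimension four without stabilization.

### e) An overview of the proofs

The normalized ℤ/2 harmonic 1-forms of a fixed metric make up a compact set. If $\pi_1(M)$ has property Fℝ, each of them is transverse to a null-homotopic loop, and so finitely many loops suffice for all of them. Surgery on these loops inserts rotationally symmetric handles. An exact flux identity, Lemma 2.4, shows that no harmonic form can be transverse to the circle orbits on the boundary of such a handle. This gives Theorem 1.1b.

Theorem 1.1a follows by applying Theorem 1.1b to a hypersurface. Theorem 1.2 combines the flux identity with the fact that an elliptic function cannot have just one simple pole.

### f) Contents and conventions

Section 2 collects the analytic tools and Section 3 treats trees and transversals. Sections 4, 5, 6 and 7 prove Theorems 1.1b, 1.1a, 1.2 and 1.3 respectively.

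The symbol $c_0$ stands for a constant that does not depend on the form, on a sequence index or on a parameter being sent to a limit. It may change between appearances. The function $\chi:\mathbb R\to[0,1]$ is smooth, equal to 1 on $(-\infty,\frac14]$ and equal to 0 on $[\frac34,\infty)$. The Laplacian is $\Delta=\mathrm{div}\,\mathrm{grad}$.

## 2. Compactness and two identities

### a) Regularity and compactness

The map $S(v)=|v|^{-1}v\otimes v$ is a bi-Lipschitz embedding of $\mathbb R^n/\{\pm1\}$ in the symmetric matrices. Convergence and Sobolev regularity of $\nu$ refer to $S(\nu)$. If $\nu$ is of class $L^2_1$, then $(\nu,\nabla\nu)$ is defined almost everywhere up to a common sign, and $\nabla\nu=0$ almost everywhere on $Z$.

Call $\nu$ a *weak solution* if it is locally $L^2_1$ and $d\nu$ and $d^*\nu$ vanish almost everywhere. A harmonic $\nu$ is a weak solution, as is seen by approximating it by $(1-\varepsilon/|\nu|)_+\nu$.

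**Lemma 2.1**: *Given $n\ge3$ and $\Lambda$, there exist $\alpha>0$ and $\kappa$ with the following property. Let $g$ be a smooth metric on the unit ball of $\mathbb R^n$ with $\Lambda^{-1}\le g\le\Lambda$ and $|\partial g|\le\Lambda$. Then each weak solution $\nu$ is harmonic. On the ball of radius $\frac12$, its $C^\alpha$ and $L^2_1$ norms are at most $\kappa\|\nu\|_2$.*

***Proof of Lemma 2.1***: The proof has three steps.

*Step 1*: Let $u$ be any two-valued $L^2_1$ form on a Euclidean ball, and set $J(u)=\sum_{i,j}(\partial_iu_j\,\partial_ju_i-\partial_iu_i\,\partial_ju_j)$. Then

$$|\partial u|^2=|du|^2+(\mathrm{div}\,u)^2+J(u),\qquad J(u)=\sum_{i,j}\partial_i(u_j\partial_ju_i-u_i\partial_ju_j).\tag{2.1}$$

The first equality is algebra. The second, meant in the sense of distributions, follows from $d(u^*\omega)=u^*d\omega$ for the forms $\omega=v_jdv_i$, which are even under $v\to-v$.

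To prove the latter identity, note that an even 1-form with compact support in $\mathbb R^n-0$ is a finite sum of terms $p\,dq$ with $p,q$ even test functions. The identity holds for these terms because $p(u)$ and $q(u)$ are ordinary bounded $L^2_1$ functions. Now cut $\omega$ off where $|v|<\varepsilon$ and where $|v|>\varepsilon^{-1}$. The resulting forms are bounded by $c_0|v|$ and their differentials by $c_0$, so dominated convergence applies.

*Step 2*: Fix a point in the ball of radius $\frac34$. Use linear coordinates centered there in which $g$ is Euclidean at the origin. On $B_r$, the equations give

$$d\nu=0,\qquad|\mathrm{div}\,\nu|\le c_0(r|\partial\nu|+|\nu|).\tag{2.2}$$

Multiply (2.1) by the square of a cut-off function on a ball of radius $c_0^{-1}$ and integrate by parts. The term with $r|\partial\nu|$ can be absorbed, and this gives the $L^2_1$ bound.

*Step 3*: Let $D(r)$ and $H(r)$ be the integrals of $|\partial\nu|^2$ and $|\nu|^2$ over $B_r$. By [DS, Theorem 0.8 and Proposition 3.10], there is $\beta\in(n-2,n-1)$ such that, for almost every $r$, the two-valued Dirichlet minimizer on $B_r$ with the boundary values of $\nu$ has energy at most $\beta^{-1}r$ times that of its boundary values.

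Replace the two values $f_1,f_2$ of the minimizer by $\pm\frac12(f_1-f_2)$. This does not increase the energy. The result is a two-valued form $u$ that agrees with $\nu$ on $\partial B_r$ and has $\int_{B_r}|\partial u|^2\le\beta^{-1}rD'$. By (2.1), $J(u)$ and $J(\nu)$ have the same integral over $B_r$. As $J(u)\le|\partial u|^2$, (2.1) and (2.2) give

$$\beta D\le rD'+c_0(r^2D+H).$$

Integrating the divergence of $|\nu|^2x$ gives $(n-1)H\le rH'+r^2D$. So, for a suitable constant $K$, the function $\Phi=D+KH$ obeys $(\beta-c_0r^2)\Phi\le r\Phi'$. Hence $D(r)\le c_0r^\beta\|\nu\|_2^2$. Morrey's lemma gives the Hölder bound with $2\alpha=\beta-n+2$.

Where $\nu\neq0$, it is locally $\pm$ a single-valued solution of an elliptic system, and so it is smooth. ∎

**Lemma 2.2**: *Suppose that smooth metrics $g_k$, defined on an exhausting sequence of open sets, converge locally uniformly to a smooth metric $g$ with locally uniform Lipschitz bounds. If $\nu_k$ is $g_k$-harmonic and the $L^2$ norms are locally bounded, then a subsequence converges locally uniformly to a $g$-harmonic two-valued form.*

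***Proof of Lemma 2.2***: Lemma 2.1 supplies a convergent subsequence whose limit is locally $L^2_1$. Near a point where the limit is nonzero, single-valued branches converge uniformly. The equations pass to the limit because they are in divergence form. ∎

### b) Two identities

Given a smooth function $f$, call $\nu$ *$f$-harmonic* if it is harmonic for the metric $e^{-2f/(n-2)}g$. The equations are then $d\nu=0$ and $d^*(e^{-f}\nu)=0$. Norms and integrals are still defined by $g$. For a Lipschitz vector field $Y$, define the quadratic form

$$E_Y(v)=(\mathrm{div}\,Y-Yf)\,|v|^2-2\langle\nabla_vY,v\rangle .$$

**Lemma 2.3**: *If $\nu$ is $f$-harmonic and $U$ is a compact domain with outward normal $\mathbf n$, then*

$$\int_Ue^{-f}E_Y(\nu)=\int_{\partial U}e^{-f}\big(|\nu|^2\langle Y,\mathbf n\rangle-2\nu(Y)\nu(\mathbf n)\big).$$

***Proof of Lemma 2.3***: The vector field $e^{-f}(|\nu|^2Y-2\nu(Y)\nu^\sharp)$ is single valued, continuous and of class $L^1_1$. The equations show that its divergence is $e^{-f}E_Y(\nu)$ off $Z$. Both sides of this equality vanish almost everywhere on $Z$. ∎

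The next lemma is the main obstruction used in this article.

**Lemma 2.4**: *Let $U$ be a compact connected domain with nonempty smooth boundary. Let $X$ be a Killing field near $U$ that is tangent to $\partial U$, and let $\nu$ be harmonic.*

- *The function $|\nu(X)|$ is subharmonic.*
- *If $\nu(X)$ has no zero on $\partial U$, then it has no zero in $U$.*

***Proof of Lemma 2.4***: Put $w=\nu(X)$. Locally off $Z$, write $\nu=du$ with $u$ harmonic. Then $w=Xu$ is harmonic too. So $|w|$ is continuous, nonnegative, and harmonic where it is positive. It is therefore subharmonic.

Suppose that $w\neq0$ on $\partial U$. Near $\partial U$, choose the sign of $\nu$ so that $w>0$; this makes $\nu$ single valued there. Since $dw=\mathcal L_X\nu$ and $X$ preserves $\mathbf n$, it follows that $\partial_{\mathbf n}w=X(\nu(\mathbf n))$. This has integral zero over $\partial U$ because $X$ is divergence free on $\partial U$.

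The nonnegative measure $\Delta|w|$ thus has total mass zero. So $|w|$ is harmonic in $U$, and it is positive by the minimum principle. ∎

## 3. Trees and closed transversals

### a) Existence

**Proposition 3.1**: *If $M$ is closed and $\pi_1(M)$ does not have property* Fℝ*, then every metric on $M$ has a ℤ/2 harmonic 1-form.*

***Proof of Proposition 3.1***: Fix an action without a fixed point. If it fixes an end, translation towards that end defines a homomorphism to $\mathbb R$. This homomorphism is nonzero, since otherwise the generators would all fix a common ray. The Hodge theorem then applies.

If no end is fixed, there is a nonconstant equivariant harmonic map $u$ from the universal cover $\tilde M$ to the tree [KS]. Two facts about it are needed.

- For small $r$, its Lipschitz constant on $B_r(p)$ is at most $c_0r^{-1}\sup_{B_{2r}(p)}\mathrm{dist}(u,u(p))$ [KS].
- For each $p$, either $u$ maps a neighborhood of $p$ into a geodesic, or $\mathrm{dist}(u(x),u(p))=o(\mathrm{dist}(x,p))$ [GS], [XS].

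Set $\nu=\pm du$ at points of the first kind and $\nu=0$ at the others. By these facts, $\nu$ is a continuous two-valued form on $M$. It is not identically zero, and it is closed and coclosed where it is nonzero.

Let $\eta\geq0$ be a nondecreasing function that vanishes near 0. The Bochner formula gives

$$\int_M\eta(|\nu|)\big(|\nabla\nu|^2+\mathrm{Ric}(\nu,\nu)\big)=-\int_M\eta'(|\nu|)\,|\nu|\,\big|d|\nu|\big|^2\le0 .$$

Let $\eta$ increase to 1 to see that $|\nabla\nu|$ is square integrable. ∎

### b) Null-homotopic transversals

**Proposition 3.2**: *Suppose that $M$ is closed and $\pi_1(M)$ has property* Fℝ*. For each ℤ/2 harmonic 1-form $\nu$, there is a smooth null-homotopic loop $\gamma$ with $\nu(\gamma')\ne0$ everywhere.*

***Proof of Proposition 3.2***: For a piecewise smooth path $c$ in $\tilde M$, set $|c|_\nu=\int|\nu(c')|$. Let $d_\nu(x,y)$ be the infimum of $|c|_\nu$ over paths from $x$ to $y$. This is a $\pi_1(M)$-invariant pseudo-metric, bounded by $c_0$ times the distance. The proof has four steps.

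*Step 1*: This step proves that $d_\nu$ is bounded.

Let $h_1,h_2$ be $d_\nu$-Lipschitz functions, and let $\phi$ be a Lipschitz map from the disk to $\tilde M$. Since $\nu$ is continuous, the differentials of $h_1\circ\phi$ and $h_2\circ\phi$ vanish almost everywhere on the kernel of $\phi^*\nu$. Their wedge product is therefore zero. By Stokes' theorem, $\oint h_1\,dh_2=0$ on every loop in $\tilde M$.

Call a path $c$ from $x$ to $y$ *$\delta$-short* if $|c|_\nu\le d_\nu(x,y)+\delta$. Let $p$ be a point on such a path. Let $\hat c$ be any other path from $x$ to $y$, and set $\varepsilon=d_\nu(p,\hat c)$. Take $h_1=(\varepsilon-d_\nu(p,\cdot))_+$ and $h_2=d_\nu(x,\cdot)$. The function $h_1$ vanishes on $\hat c$. On $c$, the measure $|\nu|-dh_2$ is nonnegative and has mass at most $\delta$. Thus

$$0=\int_ch_1\,dh_2\ \ge\ \int_ch_1|\nu|-\varepsilon\delta\ \ge\ \varepsilon^2-\varepsilon\delta .$$

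So each point of $c$ is within $\delta$ of $\hat c$.

Let $(x\cdot y)$ denote the Gromov product at a base point $o$. By connectedness, some $p\in c$ is within $\delta$ of both a $\delta$-short path from $o$ to $x$ and one from $o$ to $y$. This point has $d_\nu(o,p)\le(x\cdot y)+3\delta$. Given any $z$, it is also within $\delta$ of a $\delta$-short path from $x$ to $z$ or from $z$ to $y$. Hence

$$(x\cdot y)\ge\min\{(x\cdot z),(z\cdot y)\}-5\delta .$$

Since $\delta$ is arbitrary, the metric quotient of $(\tilde M,d_\nu)$ is 0-hyperbolic. It is connected, so it is an ℝ-tree [Ch, Lemma 2.4.13]. Its completion has a fixed point and $M$ is compact. Therefore $d_\nu<R$ for some $R$.

*Step 2*: This step finds long transversals.

Pass to the double cover of $M-Z$ on which $\nu$ is single valued. The dual vector field $V$ is divergence free, and $|V\log|\nu||\le|\nabla\nu|$. Its flow is injective and volume preserving where defined. So the variation of $\log|\nu|$ along a trajectory up to time $T$, integrated over starting points, is at most $T\int|\nabla\nu|$. Almost every trajectory therefore exists for all positive time.

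The length $|\cdot|_\nu$ of a trajectory is $\int|\nu|^2dt$, and the average of this over starting points grows linearly in $T$. Consequently there is a path $\alpha:[0,3]\to\tilde M$ with $\nu(\alpha')\ne0$ whose restrictions to $[0,1]$ and $[2,3]$ both have $|\cdot|_\nu>R$.

*Step 3*: This step finds, for each of these restrictions, a path tangent to $\ker\nu$ that leaves it and returns with the sign of $\nu$ reversed.

By Step 1, there is a smooth map $\phi$ from the disk $D$ to $\tilde M$ that sends a boundary arc $I$ to the given restriction, and sends the complementary arc $I'$ to a path with smaller $|\cdot|_\nu$.

It can be assumed that $|\nabla\nu|\circ\phi$ is integrable. To arrange this, compose $\alpha$ and both disks with the small-time flows of finitely many vector fields that span $TM$. Fubini's theorem gives integrability for almost every choice of times. The other properties persist when the times are small.

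On the double cover of $D-\phi^{-1}(Z)$, the form $\omega=\phi^*\nu$ is single valued and closed. Let $W$ be the vector field whose contraction with the area form is $\omega$. It preserves area and obeys $\omega(W)=0$. Moreover, $|W\log|\nu||\le c_0|\nabla\nu|\circ\phi$.

The field $W$ points inward along one lift of $I$ and outward along the other. Follow the trajectories from the first lift until they meet the boundary again. They sweep out their union injectively, with area element $|\omega|\,dt$. As in Step 2, almost all of them last a finite time and keep $\log|\nu|$ bounded. These end on the boundary. By Sard's theorem, applied to local primitives of $\omega$ restricted to the boundary, almost all of them end transversally.

On this set the exit map is injective and preserves the measure $|\omega|$. Over any point of $\partial D$, at most one of the two lifts has $W$ pointing outward. Since $\int_{I'}|\omega|<\int_I|\omega|$, some trajectory exits over $I$. It must do so on the second lift.

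*Step 4*: Work now in the double cover of the part of $\tilde M$ where $\nu\ne0$, with involution $\iota$. Lift $\alpha$ so that $\nu(\alpha')>0$. Step 3 gives paths tangent to $\ker\nu$ from $\alpha(s_1)$ to $\iota\alpha(s_2)$ and from $\alpha(s_3)$ to $\iota\alpha(s_4)$. Here $s_1,s_2\le1$ and $s_3,s_4\ge2$.

Follow $\alpha$ from $s_1$ to $s_3$, then the second path, then $\iota\alpha$ backwards from $s_4$ to $s_2$, and then the first path backwards. This is a loop. Give it a smooth parametrization $\gamma_0$ by $\mathbb R/\mathbb Z$. The function $a=\nu(\gamma_0')$ is nonnegative, and its integral $P$ is positive.

Let $\psi_s$ be the flow of a vector field on which $\nu$ takes the value 1. This flow preserves $\nu$. Choose a periodic function $b$ with $b'=P-a$. For small $\varepsilon>0$, the loop $\gamma(t)=\psi_{\varepsilon b(t)}\gamma_0(t)$ has

$$\nu(\gamma')=(1-\varepsilon)a+\varepsilon P>0 .$$

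Its projection to $M$ lifts to a loop in $\tilde M$, so it is null-homotopic. ∎

## 4. The proof of Theorem 1.1b

The second bullet follows from Proposition 3.1. Assume for the rest of this section that $n\ge4$ and that $\pi_1(M)$ has property Fℝ.

### a) The choice of circles

Fix a metric $g$, and let $\mathcal X(g)$ be its set of harmonic two-valued forms with $L^2$ norm 1. This set is compact in $C^0$ by Lemma 2.2.

Transversality to a loop is an open condition. So Proposition 3.2 supplies $\varepsilon>0$ and null-homotopic unit speed loops $\gamma_1,\dots,\gamma_k$ such that each $\nu\in\mathcal X(g)$ has $\min|\nu(\gamma_i')|>3\varepsilon$ for some $i$. After a small perturbation the loops are embedded and disjoint. More loops can be added at will, so $k$ can be any large integer.

Since $n\ge4$, these loops are isotopic to standard circles in disjoint balls. Choose orthonormal normal framings for which surgery on all of them gives $M_k$. The exponential map then gives coordinates $(\theta,x)\in(\mathbb R/\ell_i\mathbb Z)\times\mathbb R^{n-1}$ near $\gamma_i$. In these coordinates $g=g_0+O(|x|)$, where $g_0=d\theta^2+dx^2$.

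The metrics $g_\delta=g+\chi(|x|/\delta)(g_0-g)$ are uniformly Lipschitz and converge uniformly to $g$ as $\delta\to0$. By Lemma 2.2, for small $\delta$ each member of $\mathcal X(g_\delta)$ has $\min|\nu(\gamma_i')|>2\varepsilon$ for some $i$.

Fix such a $\delta$ and rename $g_\delta$ as $g$. The set $\mathcal X(g)$ is equicontinuous. There is thus $r_0>0$ such that $g=g_0$ where $|x|\le2r_0$, and

$$\text{each }\nu\in\mathcal X(g)\text{ has }|\nu(\partial_\theta)|\ge\varepsilon\text{ on the tube }|x|\le r_0\text{ about some }\gamma_i.\tag{4.1}$$

### b) The metrics on $M_k$

Fix $\rho\in(0,r_0/4)$. Replace the tube $|x|\le r_0$ about each $\gamma_i$ by $U_i=D^2\times S^{n-2}$, with the metric

$$dr^2+a(r)^2d\theta^2+b(r)^2g_{S^{n-2}},\qquad 0\le r\le r_0 .$$

Here $(a,b)=(1,r)$ for $r\ge\rho$, so that the metric there is $g$ and $r=|x|$. For $r\le\rho/2$, take $(a,b)=(2\pi r/\ell_i,\rho)$. The resulting manifold is $M_k$. The field $\partial_\theta$ is Killing on $U_i$ and vanishes where $r=0$.

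Let $f$ be a smooth function of $r$ with $f'<0$ on $(0,2\rho)$. Set $f=0$ where $r\ge2\rho$ and outside the $U_i$. Take $Y=r\partial_r$. Then

$$E_Y(v)\ge(n-3)|v|^2\ \text{ for }r\ge\rho,\qquad E_Y(v)\ge-rf'|v|^2\ \text{ for }r\le\rho/2 .$$

On the remaining region, $E_Y(v)\ge(-rf'-C)|v|^2$ with $C$ independent of $f$. Choose $-f'$ so large there that $E_Y$ is positive definite for all $r>0$.

The claim is that $e^{-2f/(n-2)}$ times this metric is form-free when $\rho$ is small. Suppose instead that there are nonzero $f$-harmonic forms $\nu_\rho$ for a sequence $\rho\to0$.

### c) The limit

By Lemma 2.3 and the positivity of $E_Y$, the form $\nu_\rho$ cannot vanish identically outside the sets $\{r<2\rho\}$. Normalize it to have $L^2$ norm 1 on their complement.

Let $m(s)$ be the integral of $|\nu_\rho|^2$ over the sets $\{2\rho\le r\le s\}$. Since $n-3\ge1$, Lemma 2.3 on $\{r\le s\}$ gives $m(s)\le s\,m'(s)$. It follows that $m(s)\le s/r_0$.

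By Lemma 2.2, a subsequence converges locally uniformly on $M-\bigcup\gamma_i$ to a harmonic form $\nu$. The bound on $m$ shows that $\nu$ has $L^2$ norm 1.

**Lemma 4.1**: *The form $\nu$ extends to an element of $\mathcal X(g)$.*

***Proof of Lemma 4.1***: Work in one of the flat tubes. The tensor $\nabla\nu$ is symmetric and trace free, so $|d|\nu||^2\le\frac{n-1}n|\nabla\nu|^2$. By the Bochner formula, $u=|\nu|^{(n-2)/(n-1)}$ is then subharmonic where $x\ne0$.

The function $u$ lies in $L^q$ for $q=2(n-1)/(n-2)$. Hölder's inequality gives

$$s^{-2}\int_{|x|\le s}u\ \le\ c_0\,s^{n/2-2}\,\|u\|_{L^q(|x|\le s)},$$

which tends to 0 with $s$ because $n\ge4$. Multiply a nonnegative test function by $1-\chi(|x|/s)$ and let $s\to0$. This shows that $u$ is subharmonic across $x=0$. Hence $\nu$ is bounded.

The rescaled form of Lemma 2.1 now bounds the integral of $|\nabla\nu|^2$ over $\{s\le|x|\le2s\}$ by $c_0s^{n-3}$. These bounds are summable over dyadic $s$. So $\nu$ is a weak solution on $M$, and Lemma 2.1 applies. ∎

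By (4.1) and Lemma 4.1, there is an index $i$ such that $\nu_\rho(\partial_\theta)$ has no zero on $\partial U_i$ when $\rho$ is small. The field $\partial_\theta$ is Killing for the conformally changed metric. Lemma 2.4 then says that $\nu_\rho(\partial_\theta)$ has no zero in $U_i$. This is impossible, because $\partial_\theta$ vanishes where $r=0$. Theorem 1.1b is proved. ∎

## 5. The proof of Theorem 1.1a

### a) Adding handles of index at least three

**Proposition 5.1**: *Let $P$ be a closed manifold with a form-free metric $g_P$. If the closed manifold $M$ is obtained from $P\times[-1,1]$ by attaching handles of index at least 3, then $M$ has a form-free metric.*

***Proof of Proposition 5.1***: The proof has three steps.

*Step 1*: Let $W=M-P\times(-1,1)$. There is a Morse function $\varphi\ge0$ on $W$ that has $\partial W$ as its zero set, as a regular level, and whose critical points all have index at least 3.

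Choose a metric on $W$ that equals $g_P+d\varphi^2$ near $\partial W$. Near each critical point, take it to be Euclidean in coordinates where

$$\varphi=\text{const}-\tfrac12|x_-|^2+\tfrac1{4n}|x_+|^2 .$$

Set $Y=-\nabla\varphi$. At a critical point, $\mathrm{div}\,Y\ge\frac52$ and $\nabla Y\le1$. For the weight $f=\text{const}+L\varphi$,

$$E_Y(v)=(\mathrm{div}\,Y+L|d\varphi|^2)|v|^2-2\langle\nabla_vY,v\rangle .$$

This is at least $\frac14|v|^2$ on all of $W$ when $L$ is large.

*Step 2*: Write $M$ as the union of $W$ and $P\times[-L,L]$, with the metric $g_P+dy^2$ on the latter. On this cylinder, let $f$ be an even function of $y$ that equals $y^2/2$ for $|y|\le L-1$. Require that $f'\ge1$ for $y\ge1$, and that $f'=L$ near $y=L$. Extend $f$ to $W$ as $f(L)+L\varphi$.

Extend $Y$ to the cylinder as $-\zeta(y)\partial_y$, where $\zeta$ is odd and equals 1 for $y\ge1$. Then $E_Y(v)\ge\frac14|v|^2$ outside $P\times[-1,1]$. By Lemma 2.3, each $f$-harmonic $\nu$ obeys

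$$\int_Me^{-f}|\nu|^2\le c_0\int_{P\times[-1,1]}|\nu|^2 .$$

Suppose that nonzero $f$-harmonic forms exist for a sequence $L\to\infty$. Normalize the integral on the right to be 1. Lemma 2.2 gives a nonzero limit $\nu$ on $P\times\mathbb R$. It is $f$-harmonic for $f=y^2/2$, and $e^{-f}|\nu|^2$ is integrable.

*Step 3*: Locally off $Z$, write $\nu=du$, so that $\Delta u-y\partial_yu=0$. Then $w=\nu(\partial_y)$ obeys $\Delta w-y\partial_yw=w$. Test the resulting equation for $|w|$ against $e^{-f}\psi^2(|w|-\varepsilon)_+$, with $\psi$ compactly supported, and let $\varepsilon\to0$. The result is

$$\int e^{-f}\psi^2w^2\le\int e^{-f}|d\psi|^2w^2 .$$

Let $\psi$ increase to 1 to see that $w=0$. Then $\mathcal L_{\partial_y}\nu=dw=0$ off $Z$. By continuity, $\nu$ is pulled back from $P$, where it is a ℤ/2 harmonic 1-form. This contradicts the choice of $g_P$. ∎

### b) The choice of hypersurface

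***Proof of Theorem 1.1a***: One direction is Proposition 3.1. For the other, suppose that $n\ge5$ and that $\pi_1(M)$ has property Fℝ.

Fix a handle decomposition of $M$. Let $N$ be the union of the handles of index at most 2, and let $P_0=\partial N$. Both $N$ and its complement are built on $P_0$ from handles of index at least 3, since $n-2\ge3$. So $P_0$ is connected and $\pi_1(P_0)\cong\pi_1(M)$.

Introduce $k$ cancelling pairs of 2-handles and 3-handles. This replaces $P_0$ by $P_0\#k(S^2\times S^{n-3})$, and both sides of the new hypersurface are still built from handles of index at least 3. The hypersurface has dimension at least 4, so Theorem 1.1b gives it a form-free metric when $k$ is large. Now apply Proposition 5.1. ∎

## 6. The proof of Theorem 1.2

Suppose that the theorem is false. Then there is a sequence of slopes $(a,b)$, with $b\neq0$ and $b/a\to0$, whose fillings have no form-free metric. The condition $b/a\to0$ does not depend on the choice of $\mu$. The sequence index is suppressed below. Set $L=|a/b|^{1/2}$ and $\rho=1/L$.

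### a) The metrics

Let $T=\mathbb R^2/\mathbb Z^2$. Let $z=re^{i\varphi}$ be the Euclidean coordinate centered at $p=0$, and set $r_0=\frac1{20}$. Write $F$ for the complement in $T$ of the disk $\{r<r_0\}$.

Represent $A$ by an area preserving diffeomorphism $\Phi$ that is the identity on $\{r\le2r_0\}$; a product of shears will do. Choose a smooth family of metrics $h_\tau$ on $T$ with $h_{\tau+1}=\Phi^*h_\tau$. Require that each has the standard area form and is Euclidean on $\{r\le2r_0\}$.

Give the mapping torus of $\Phi$ the metric $dt^2+h_{t/L}$. The union of the fibers $F$ is $M_0$. Take $\lambda$ and $\mu$ to be the $\varphi$-circle and the $t$-circle on its boundary.

Replace the tube $\{r\le r_0\}$ by the filling solid torus $U$, with a metric $dr^2+G(r)$ that is invariant under translations in $(t,\varphi)$. Require this metric to be unchanged for $r\ge\rho$, and to be the product of a flat disk and a circle for $r\le\rho/2$. Then $\partial_t$ and $\partial_\varphi$ are Killing fields on $U$. The combination

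$$X=\partial_\varphi+\frac{bL}{2\pi a}\,\partial_t$$

vanishes on the core. Note that $bL/a\to0$.

Given $t_0$, let $\zeta(t)=e^{-\mathrm{dist}(t,t_0)}$ on $\mathbb R/L\mathbb Z$. Set $Y=\tilde\zeta\,r\partial_r$. Here $\tilde\zeta$ equals $\zeta$ for $r\ge\rho$, equals 1 for $r\le\rho/2$, and is a convex combination of the two in between.

Choose a smooth nonincreasing weight $f(r)$ such that:

- $f=0$ where $r\ge4\rho$ and on $M_0$.
- $f=L$ where $2\rho\le r\le3\rho$.
- $E_Y$ is positive definite where $0<r\le\rho$, for every $t_0$.

The last condition is arranged as in Section 4b, using $\tilde\zeta\ge e^{-L}$.

By assumption, each filling has a nonzero $f$-harmonic form $\nu$. Write $w_t=\nu(\partial_t)$, $w_\varphi=\nu(\partial_\varphi)$ and $w_r=\nu(r\partial_r)$.

### b) A priori bounds

Let $m=\sup_{M_0}|\nu|$. By the first bullet of Lemma 2.4, $|w_t|$ and $|w_\varphi|$ are at most $m$ on $U$.

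Where $r\ge\rho$, one has

$$E_Y(\nu)=\zeta\,(2w_t^2-rf'|\nu|^2)-2\zeta'w_tw_r\ \ge\ -2\zeta|w_tw_r| .$$

For $s\in[\rho,r_0]$, Lemma 2.3 on $\{r\le s\}$ therefore gives

$$e^{-f(s)}\!\int_{r=s}\!\zeta\,(w_r^2-w_\varphi^2-s^2w_t^2)\,d\varphi\,dt\ \le\ 2\int_\rho^s\!\Big(\int e^{-f}\zeta\,|w_tw_r|\,d\varphi\,dt\Big)\,r\,dr .$$

Use $2|w_tw_r|\le m^2+w_r^2$ and Gronwall's inequality to conclude that

$$e^{-f(s)}\!\int_{r=s}\!\zeta w_r^2\,d\varphi\,dt\le c_0m^2,\qquad e^{-f(s)}\!\int_{r=s}\!\zeta\,(w_r^2-w_\varphi^2)\,d\varphi\,dt\le c_0s^2m^2 .\tag{6.1}$$

If $m=0$, then $\nu$ vanishes for $r\ge\rho$, and Lemma 2.3 makes it vanish for $r\le\rho$ as well. So $m>0$. Normalize $\nu$ so that $m=1$.

### c) The limits

Choose a time $t_0$ for each member of the sequence and translate it to 0. By (6.1) and Lemma 2.2, a subsequence converges locally uniformly to a harmonic two-valued form on $\mathbb R\times(T-p)$. The limit metric is $dt^2+h_\tau$ for some $\tau$. Any form obtained in this way is called a *limit*.

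**Lemma 6.1**: *Each limit has the form $\pm(c\,dt+\beta)$, with $|c|$ constant and $\beta$ a two-valued form on $T-p$ that is independent of $t$. There is a number $\sigma\ge0$, depending on the limit, such that*

$$\big||\beta(\partial_\varphi)|-\sigma\big|\le c_0r^{1/2}\quad\text{for }r\le r_0.\tag{6.2}$$

*If $\sigma=0$, then $\beta$ is $\pm$ an ordinary harmonic 1-form on $(T,h_\tau)$. In this case it is either identically zero or nowhere zero.*

***Proof of Lemma 6.1***: The function $|w_t|$ of a limit is bounded and subharmonic. The manifold $\mathbb R\times(T-p)$ has compactly supported cut-off functions tending to 1 with Dirichlet integrals tending to 0: use a linear cut-off in $t$ and a logarithmic one in $r$. So $|w_t|$ is constant. It follows that $\mathcal L_{\partial_t}\nu=dw_t=0$ off $Z$, which gives the asserted form.

The quadratic differential $q=(2\beta^{1,0})^2$ is continuous, and it is holomorphic where it is nonzero. By Radó's theorem it is holomorphic on $T-p$.

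Near $p$, write $q=Q\,dz^2/z^2$. Then $|Q|=w_r^2+w_\varphi^2$ and $\mathrm{Re}\,Q=w_r^2-w_\varphi^2$. The first bound in (6.1) shows that $Q$ has bounded integrals on circles, so $Q$ is holomorphic at 0. The second shows that $\mathrm{Re}\,Q(0)\le0$.

The maximum principle gives $|Q|\le1$ for $r\le r_0$, and so $|Q(z)-Q(0)|\le c_0r$. Since $|w_\varphi|=|\mathrm{Im}\sqrt Q|$, the bound (6.2) holds with $\sigma=|\mathrm{Im}\sqrt{Q(0)}|$.

If $\sigma=0$, then $Q(0)=0$ because $\mathrm{Re}\,Q(0)\le0$. So $q$ has at most one pole on the torus, and that pole is simple. The residue theorem rules it out. Thus $q$ is a constant multiple of the square of the holomorphic 1-form. ∎

### d) The three cases

*Case 1: Some limit has $\sigma=\sigma_*>0$.* Pass to the subsequence that gives this limit. Fix $r_1\le r_0$ with $c_0r_1^{1/2}\le\sigma_*/10$, where $c_0$ is the constant in (6.2). Let $C_t$ be the circle $r=r_1$ at time $t$.

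Far along the sequence, the oscillation of $|w_\varphi|$ on every $C_t$ is at most $3\sigma_*/10$; otherwise some limit would violate (6.2). The mean of $|w_\varphi|$ on $C_{t_0}$ is at least $8\sigma_*/10$.

As long as $w_\varphi$ has no zero on $C_t$, this mean is $1/2\pi$ times a period of the closed form $\nu$, and so it is constant in $t$. By continuity, $|w_\varphi|\ge\sigma_*/2$ on the whole torus $r=r_1$.

Since $|w_t|\le1$ and $bL/a\to0$, the function $\nu(X)$ eventually has no zero on this torus. This contradicts Lemma 2.4, because $X$ vanishes on the core.

*Case 2: All limits have $\sigma=0$, and one has $\beta\ne0$.* Pass to the subsequence that gives this limit. The restriction of $\nu$ to the fiber $F$ at time $t_0$ is then nowhere zero and has a single-valued branch. Its class in $H^1(F;\mathbb R)=H^1(T;\mathbb R)$ converges to $\pm[\beta]\neq0$. As $t$ increases, this class is constant for as long as the restriction has no zero.

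Suppose that a first zero occurs at a time $t_1\le t_0+L$ for infinitely many members of the sequence. A limit centered at $t_1$ has a fiber part with a zero. By Lemma 6.1, that fiber part vanishes identically. The conserved classes would then tend to zero, which they do not.

So the class persists up to time $t_0+L$. It is then an eigenvector of $\Phi^*$ with eigenvalue $\pm1$. This contradicts $|\mathrm{tr}A|>2$.

*Case 3: Every limit is $\pm c\,dt$.* Let $\psi$ be a cut-off function of $r/\rho$ that is 0 for $r\le2\rho$ and 1 for $r\ge3\rho$. Define the periodic function

$$\mathfrak m(t)=\int_{\{t\}\times T}\psi\,e^{-f}|w_t| .$$

Since $|w_t|\le1$, the values $\mathfrak m(t_0)$ converge to $|c|$ for any limit. The normalization $m=1$ gives $\max\mathfrak m\to1$. Also, far along the sequence, $\mathfrak m(t)\ge\frac12$ implies that $w_t$ has no zero on $\{t\}\times F$.

Let $J$ be an interval on which $\mathfrak m>\frac12$, and choose the sign of $\nu$ on $J\times F$ so that $w_t>0$. The area form of $h$ does not depend on $t$. So a local primitive $u$ of $\nu$ on $J\times F$ obeys

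$$\partial_t^2u+\mathrm{div}_T(h^{-1}d_Tu)=0 .$$

Differentiate in $t$ to get $\Delta w_t=-\mathrm{div}_TV$. Here $V=(\partial_th^{-1})\,d_Tu$ is supported where $r\ge2r_0$. Where $r<2r_0$, Lemma 2.4 says that $|w_t|$ is subharmonic for the weighted Laplacian. Consequently

$$\mathrm{div}(e^{-f}\nabla|w_t|)\ge-\mathrm{div}_TV\quad\text{on }J\times\{r>\rho\}.$$

Multiply by $\psi$ and integrate over the fiber. The right side integrates to zero. Since $f=L$ on the support of $d\psi$, the result is

$$\mathfrak m''\ge-c_0e^{-L}$$

on $J$, in the sense of distributions.

Take $J$ to be the maximal such interval containing a maximum point $t_*$ of $\mathfrak m$. Then $\mathfrak m(t)\ge\mathfrak m(t_*)-c_0e^{-L}(t-t_*)^2$ on $J$. Since $L^2e^{-L}\to0$, the interval $J$ eventually contains a full period.

Thus $w_t$ has no zero on $M_0$. By Lemma 2.4 it has none on $U$ either. The branch of $\nu$ with $w_t>0$ is then an ordinary nonzero harmonic 1-form on the filling. But the filling has first Betti number zero, because $H_1(M_0;\mathbb Q)$ is generated by $\mu$, the class $\lambda$ is zero there, and $b\ne0$.

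Each case is impossible, and Theorem 1.2 follows. ∎

## 7. The proof of Theorem 1.3

The Weitzenböck formula [T1, (2.3)] holds in every dimension. It gives

$$\int_M|F_A|^2+|\nabla_A\mathfrak a|^2+|\mathfrak a\wedge\mathfrak a|^2\le\mathfrak F+c_0\int_M|\mathfrak a|^2 .\tag{7.1}$$

So it suffices to bound $\|\mathfrak a\|_2^2$ by a multiple of $1+\mathfrak F$. Suppose that a sequence violates every such bound, and set $\hat a=\mathfrak a/\|\mathfrak a\|_2$. By (7.1), $\nabla_A\hat a$ is bounded in $L^2$. The forms $d_A\hat a$, $d_A^*\hat a$ and $\hat a\wedge\hat a$ tend to zero in $L^2$.

Define tensors, equal to zero where $\hat a=0$, by

$$S_{il}=|\hat a|^{-1}\langle\hat a_i,\hat a_l\rangle,\qquad K_{ijl}=|\hat a|^{-1}\langle\hat a_i,\nabla_{A,j}\hat a_l\rangle .$$

They are bounded in $L^2_1$ and in $L^2$ respectively. Pass to a subsequence so that $S$ converges in $L^2$ and almost everywhere, and $K$ converges weakly.

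In $\mathfrak{su}(2)$, the quantity $|[\hat a_i,\hat a_l]|^2$ is a constant multiple of $|\hat a_i|^2|\hat a_l|^2-\langle\hat a_i,\hat a_l\rangle^2$. So the limit of $S$ has rank at most one. It is $S(\nu)$ for a two-valued $L^2_1$ form $\nu$ with $\|\nu\|_2=1$.

The limit of $K$ is symmetric and trace free in $(j,l)$. Where $\nu\neq0$, let $\Pi$ be the projection orthogonal to $\nu$, acting on the index $i$. Then

$$|\Pi K|\le\big(\mathrm{tr}(\Pi S)/\mathrm{tr}\,S\big)^{1/2}\,|\nabla_A\hat a| ,$$

and the first factor is bounded and tends to zero almost everywhere. On this set, the limit of $K$ is therefore $|\nu|^{-1}\nu_iB_{jl}$ with $B$ symmetric and trace free.

Pass to the limit in $\nabla_j\langle\hat a_i,\hat a_l\rangle=|\hat a|(K_{ijl}+K_{lji})$ to obtain

$$\nabla_j(\nu_i\nu_l)=\nu_iB_{jl}+\nu_lB_{ji}.$$

Hence $\nabla\nu=B$ where $\nu\ne0$, and $\nu$ is a weak solution. By Lemma 2.1 it is a ℤ/2 harmonic 1-form. This contradicts the assumption that the metric is form-free. ∎
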